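\documentclass[12pt]{amsart}
\usepackage{amsmath,amscd,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}_m}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title{Moduli Spaces and the Motives of All Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a complex number $\lambda\neq0,1$, and remove from $\M_{0,n}$
the configurations in which some four points have cross-ratio
$\lambda$. We prove that, up to twist and shift, the motive of any
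smooth quasi-projective variety over $\Q(\lambda)$ is a direct
summand of the motive of this open set for all large $n$. Every
Nori motive over $\Q(\lambda)$ is, up to twist, a subquotient of its
cohomology. In particular, the full motivic Galois group of $\Q$
acts faithfully on the cohomology of the spaces of configurations
without harmonic quadruples, and these spaces give all periods up to
powers of $2\pi i$.
\end{abstract}

\section{Introduction}
\subsection{Motives and Periods}
Goncharov and Manin \cite{GM} realized the multiple $\zeta$-values
as periods of the motives
\begin{equation}\label{pair}
H^{n-3}(\Mb_{0,n}-A,\;B-B\cap A),
\end{equation}
where $A$ and $B$ are unions of boundary divisors. Wang \cite{Wa}
allowed $A$ to contain certain fibers of the forgetful maps to
$\Mb_{0,4}$, and obtained the multiple polylogarithms. In both cases
(\ref{pair}) is a mixed Tate motive. It is now known that multiple
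$\zeta$-values account for all mixed Tate motives over $\Z$, by
Brown \cite{Br}, and that multiple polylogarithms account for all
mixed Tate motives over a number field, by Kupers, Rudenko and
Sierra \cite{KRS}.

The non-boundary divisors of \cite{Wa} single out three of the marked
points, so the symmetric group does not preserve them. We ask which
motives appear when the symmetry is restored. The answer is that all
of them do, whether mixed Tate or not, and that the divisor $B$ is
no longer needed.

\subsection{Moduli Spaces}
Let $S$ be a set of $n\geq4$ labels containing $0,1,\infty$. We put
these three marked points at $0,1,\infty\in\PP^1$, so that
$\M_{0,n}=\M_{0,S}$ is an open subset of $(\PP^1)^{n-3}$. Each ordered
quadruple $I$ of distinct labels defines a forgetful map
$\pi_I:\Mb_{0,S}\to\Mb_{0,4}=\PP^1$, given by the cross-ratio
\[
[w',w,a,b]=\frac{(w'-a)(w-b)}{(w'-b)(w-a)}.
\]
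The non-boundary divisors of \cite{Wa} are the fibers
$\pi_I^{-1}(\lambda)$ for which $I$ contains $0$, $1$ and $\infty$.

Throughout, $\Lambda\subset\C-\{0,1\}$ is a finite non-empty set and
$F=\Q(\Lambda)$. Every finitely generated subfield of $\C$ has this
form. Put
\[
U_n=U_n(\Lambda)=\M_{0,S}-\bigcup_I\pi_I^{-1}(\Lambda).
\]
This is a smooth affine rational variety over $F$. The $U_n$ are
stable under permutations and under forgetting points. For
$\Lambda=\{-1\}$, they parametrize the configurations which contain
no harmonic quadruple. We denote by $U_n'\supset U_n$ the open set
obtained by using only those $I$ which contain $0$ or $\infty$.

\subsection{Main results}
In section $2$, we express the evaluation of a polynomial by a chain
of cross-ratio conditions. We arrange the computation so that any
four marked points carry almost no information about it.

In section $3$, we compute the motive attached to this chain and
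prove the key proposition: \emph{its relevant part is still a direct
summand after all the other cross-ratio divisors are removed}.

In section $4$, we deduce the two main theorems. Write $M(X)$ for the
motive of $X$ in Voevodsky's category $DM_{gm}(F)$, with integer
coefficients.

\begin{theorem}\label{main}
Let $X$ be a smooth quasi-projective variety over $F$. There are
integers $p,q,n_0\geq0$ such that $M(X)(p)[q]$ is a direct summand of
$M(U_n)$ for all $n\geq n_0$. It is also a direct summand of
$M(\Omega)$ for every open set $\Omega$ with
$U_n\subset\Omega\subset U_n'$.
\end{theorem}

In particular, every Chow motive over $F$ is a direct summand of a
twist and shift of some $M(U_n)$. The next theorem concerns Nori
motives with rational coefficients.

\begin{theorem}\label{nori}
(a) Let $X$ be any quasi-projective variety over $F$, $Z\subset X$ a
closed subvariety, and $k\geq0$. There are $p,k'\geq0$ such that
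$H^k(X,Z)(-p)$ is a direct summand of $H^{k'}(U_n)$ for all large $n$.

(b) Every Nori motive over $F$ is a subquotient of a Tate twist of
some $H^{k'}(U_n)$. Hence the motivic Galois group of $F$ acts
faithfully on $\bigoplus_nH^*(U_n)$.
\end{theorem}

The two labels $0,\infty$ in the definition of $U_n'$ cannot be
reduced to one. If we use only the quadruples containing $\infty$,
then all the conditions are linear. We get the complement of a
hyperplane arrangement, whose $H^k$ is a sum of copies of $\Q(-k)$.

In section $5$, we apply this to $\Lambda=\{-1\}$ and obtain all
periods and all $\ell$-adic cohomology groups of quasi-projective
varieties over $\Q$. We end with the example of the dilogarithm.

\begin{remark}
The closest earlier results are Mn\"ev's universality theorem for
configurations in the plane \cite{Mn,LV}, and the theorem of Belkale
and Brosnan \cite{BB} that graph hypersurfaces generate a localized
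ring of motives. There a matroid or a graph is chosen to suit the
given variety. Here the spaces $U_n$ are fixed in advance, so we have
to control all the divisors which take no part in the computation.
Computing a polynomial by a product of elementary matrices is an idea
from complexity theory \cite{BC}, and the auxiliary variables of
section $2$ are modeled on masking in cryptography \cite{ISW}. The
hypersurfaces of Lemma \ref{conic} are familiar in affine geometry
\cite{KZ}.
\end{remark}

\begin{remark}
These theorems do not settle Goncharov's conjecture that multiple
polylogarithms span the framed mixed Tate motives over an arbitrary
field. They place every mixed Tate motive in the cohomology of a genus
zero moduli space, but inside a motive which is not itself mixed Tate.
\end{remark}

\section{Geometry of the cross-ratio divisors}
Reordering a quadruple replaces $\lambda$ by its images under the
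group generated by $\lambda\mapsto1-\lambda$ and
$\lambda\mapsto\lambda^{-1}$. So we may assume that $\Lambda$ is stable
under these two maps. This changes none of $F$, $U_n$, $U_n'$.

\subsection{Elementary transformations}
Consider a finite set of variables $x$. Let $T$ be the torus with
these coordinates, and let $R=F[x^{\pm1}]$ be its coordinate ring.

\begin{definition}
For $\lambda\in\Lambda$, the following elements of $PGL_2(R)$ are
called elementary:
\[
\alpha_{\lambda,a}=\begin{pmatrix}\lambda&(1-\lambda)a\\0&1\end{pmatrix},
\qquad
\beta_{\lambda,a}=\begin{pmatrix}1&0\\(1-\lambda)a^{-1}&\lambda\end{pmatrix}.
\]
In the first, $a$ is $0$, $1$ or a variable. In the second, $a$ is
$\infty$, $1$ or a variable.
\end{definition}

They act on $\PP^1$ by fractional linear transformations. For four
distinct points we have
\begin{equation}\label{gate}
\begin{aligned}
w'=\alpha_{\lambda,a}(w)&\iff[w',w,a,\infty]=\lambda,\\
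w'=\beta_{\lambda,a}(w)&\iff[w',w,a,0]=\lambda .
\end{aligned}
\end{equation}
For $t\in R$, let $\tau_t$ be the translation $w\mapsto w+t$.

\begin{lemma}\label{words}
(1) If $a$ is $1$ or a variable, then $\tau_{\pm a}$ is a product of
transformations $\alpha_{\lambda,0}$ and $\alpha_{\lambda,a}$ with
$\lambda\in\Lambda$.

(2) Let $t$ be, up to sign, a product of elements of $\Lambda$ and of
squares of variables. Then $\tau_t$ is a product of elementary
transformations which involve only the variables occurring in $t$.
\end{lemma}

\begin{proof}
The inverse of an elementary transformation is obtained by replacing
$\lambda$ with $\lambda^{-1}$. We have
$\alpha_{\lambda,a}\alpha_{\lambda,0}^{-1}=\tau_{(1-\lambda)a}$. The same
formula for $1-\lambda$ gives $\tau_{\lambda a}$, and the product of the
two is $\tau_a$. This proves (1).

In the same way, the $\beta_{\lambda,a}$ and $\beta_{\lambda,\infty}$
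give the lower unipotent matrices with entry $\pm a^{-1}$. So we obtain
\[
\begin{pmatrix}1&a\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-a^{-1}&1\end{pmatrix}
\begin{pmatrix}1&a\\0&1\end{pmatrix}
=\begin{pmatrix}0&a\\-a^{-1}&0\end{pmatrix},
\]
which acts by $w\mapsto-a^2/w$. Composing with the case $a=1$ gives
$w\mapsto a^2w$. We also have $\alpha_{\lambda,0}(w)=\lambda w$. Conjugating
$\tau_{\pm1}$ by a product of these dilations proves (2).
\end{proof}

\subsection{A polynomial and its partial sums}
Fix a non-zero homogeneous polynomial $h\in F[z_1,\dots,z_N]$ of degree
$d$ which is divisible by $z_1$. Only its zero set will matter, so we
may assume that its coefficients lie in $\Z[\Lambda]$. Put $K=8d+1$.
Take variables $y_{i,s}$ for $1\leq i\leq N$, $1\leq s\leq K$, and set
\[
\ell_i=\sum_{s=1}^K(-1)^sy_{i,s}^2,\qquad f=h(\ell_1,\dots,\ell_N).
\]
Write $f=P_1+\dots+P_G$, where each $P_g$ is, up to sign, a product of
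elements of $\Lambda$ and of $d$ squares of variables. Repetitions are
allowed.

Next take variables $u_{g,g',s}$ for $0\leq g<g'\leq G$ and
$1\leq s\leq K$. We call them \emph{masks}. For $0\leq g\leq G$, let
$Q_g$ be the following non-empty list of terms, in any order:
\[
u_{g,g',s}\quad(g'>g,\ 1\le s\le K),\qquad
-u_{g',g,s}\quad(g'<g,\ 1\le s\le K).
\]
Let $t_1,\dots,t_J$ be the concatenated list
\begin{equation}\label{list}
Q_0,\;P_1,\;Q_1,\;P_2,\;\dots,\;P_G,\;Q_G,
\end{equation}
and put $\sigma_j=t_1+\dots+t_j$ for $0\leq j\leq J$. Each mask occurs
twice, with opposite signs, so $\sigma_J=f$. Each $t_j$ involves at most
$d$ variables.

From now on, the coordinates of $T$ are the $y_{i,s}$, the masks, and
any number of further variables which are not used. The morphism
$\ell=(\ell_1,\dots,\ell_N):T\to\A^N$ is smooth. Let $L=\ell^{-1}(0)$.
Each $\ell_i$ is a non-degenerate isotropic quadratic form of rank
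$K\geq3$ in its own set of variables. Hence $L$ is irreducible and
rational over $F$, and $L(F)$ is Zariski dense in $L$. The function $f$
vanishes on $L$. The next proposition says that four partial sums and a
few variables can detect no other equation of $L$.

\begin{proposition}\label{mask}
Let $\Xi_0$ be a set of at most $4d$ variables, and let
$0\leq j_1,\dots,j_4\leq J$. Then every non-zero element of the subring
\[
F[\Xi_0^{\pm1},\sigma_{j_1},\dots,\sigma_{j_4}]\subset R
\]
has the form $f^e\psi$, where $e\geq0$ and $\psi\in R$ does not vanish
identically on $L$.
\end{proposition}

\begin{proof}
Say that $j$ \emph{touches} $Q_g$ if $t_j$ or $t_{j+1}$ belongs to the
part $Q_g$ of the list (\ref{list}). An index touches at most one $Q_g$.
Call $g\in\{1,\dots,G\}$ \emph{exceptional} if one of $j_1,\dots,j_4$
touches $Q_g$. Let $\Xi$ consist of $\Xi_0$ and the variables of the
$P_g$ with $g$ exceptional. Then $|\Xi|\leq8d<K$.

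Let $E$ be the $F$-span of $\sigma_{j_1},\dots,\sigma_{j_4}$. An element
$\eta\in E$ is the sum of a polynomial in the $y_{i,s}$ and a linear form
in the masks. Let $\rho(\eta)$ be the part of this linear form which
involves the masks outside $\Xi$. We claim that
\begin{equation}\label{ker}
\rho(\eta)=0\ \Longrightarrow\ \eta\in F\cdot f+F[\Xi].
\end{equation}
Indeed, we can write $\eta=\sum_jb_jt_j$ with $b_j=b_{j+1}$ unless
$j\in\{j_1,\dots,j_4\}$. If $g$ is not exceptional, then $P_g$ and all
terms of $Q_g$ have the same coefficient, which we call $b(g)$. If
$g<g'$ are both non-exceptional, each of the $K$ masks $u_{g,g',s}$ has
coefficient $b(g)-b(g')$ in $\eta$. One of these masks lies outside
$\Xi$. So if $\rho(\eta)=0$, all the $b(g)$ have a common value $b$; we
take $b=0$ if every $g$ is exceptional. Then $\eta-bf$ is a linear
combination of exceptional $P_g$ and of masks in $\Xi$. This proves
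(\ref{ker}).

Choose $\eta_1,\dots,\eta_c\in E$ whose images form a basis of $\rho(E)$,
and put $R'=F[\Xi^{\pm1},\eta_1,\dots,\eta_c]$. By (\ref{ker}), the ring
in the statement is contained in $R'[f]$.

We show that the restriction $R'\to F(L)$ is injective. Each $\ell_i$
involves a variable outside $\Xi$, so the elements of $\Xi$ are
algebraically independent on $L$. Let $F_1\subset F(L)$ be the subfield
generated by $\Xi$ and all the $y_{i,s}$. The masks outside $\Xi$ are
algebraically independent over $F_1$, and
$\eta_i-\rho(\eta_i)\in F_1$. Hence $\eta_1,\dots,\eta_c$ are algebraically
independent over $F_1$, and injectivity follows.

Now write a non-zero element as $\sum_{i\geq e}c_if^i$ with $c_i\in R'$
and $c_e\neq0$. It equals $f^e\psi$ with
$\psi=c_e+c_{e+1}f+\cdots$, and $\psi|_L=c_e|_L\neq0$.
\end{proof}

\subsection{The chain of divisors}
Using Lemma \ref{words}, write each of $\tau_{t_1},\dots,\tau_{t_J}$ as a
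product of elementary transformations. Let $\gamma_1,\dots,\gamma_m$ be
all the factors, in the order in which they are applied. Put
$\Gamma_i=\gamma_i\cdots\gamma_1$ and $\Gamma_0=1$. Then $\Gamma_m=\tau_f$.
Each $\Gamma_i$ consists of some $\tau_{\sigma_j}$ followed by a part of the
word for $\tau_{t_{j+1}}$. So we can fix a matrix representing $\Gamma_i$
such that
\begin{equation}\label{local}
\Gamma_i\in GL_2\bigl(F[\Xi_i^{\pm1},\sigma_j]\bigr)
\end{equation}
for one index $j$ and a set $\Xi_i$ of at most $d$ variables.

Let $S$ consist of $0,1,\infty$, the coordinates of $T$, and new labels
$w_1,\dots,w_{m-1}$. Because of the unused variables, $n=|S|$ can be any
sufficiently large integer, while $m$ stays fixed. The space $\M_{0,S}$ is
open in $T\times(\PP^1)^{m-1}$. Put $w_0=w_m=1$. Then on $U_n'$ we have
\begin{equation}\label{chain}
w_i\neq\gamma_i(w_{i-1}),\qquad i=1,\dots,m.
\end{equation}
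This follows from (\ref{gate}), provided that the four labels involved
are distinct. That is clear for $1<i<m$. For $i=1$ and $i=m$, note that
the list (\ref{list}) begins and ends with a mask. So $\gamma_1$ and
$\gamma_m$ have the form $\alpha_{\lambda,a}$ with $a$ equal to $0$ or to a
mask, and the labels are again distinct.

We change coordinates on $T\times(\PP^1)^{m-1}$ by
\[
v_i=\Gamma_i^{-1}(w_i).
\]
Then $v_0=1$ and $v_m=1-f$, and (\ref{chain}) becomes $v_i\neq v_{i-1}$.

\section{The varieties $V_i$ and the tube maps}
\subsection{The Gysin triangle}
We use two properties of $DM_{gm}(F)$; see \cite{Vo,De}. First, a Zariski
locally trivial bundle of affine spaces induces an isomorphism of motives.
Second, a smooth closed subvariety $Z$ of pure codimension $c$ in a smooth
variety $X$ gives a distinguished triangle
\[
M(Z)(c)[2c-1]\xrightarrow{\ \partial\ }M(X-Z)\longrightarrow M(X)
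\longrightarrow M(Z)(c)[2c].
\]
It is natural for those morphisms $X'\to X$ of smooth varieties for which
the scheme-theoretic preimage of $Z$ is smooth of pure codimension $c$. We
call $\partial$ the \emph{tube map}. If $M(X-Z)\to M(X)$ has a section,
then $\partial$ is a split monomorphism. This happens, for example, when
$M(X)=\Z$ and $X-Z$ has an $F$-point.

\subsection{The varieties $V_i$}
For $1\leq i\leq m$, give $\A^N\times(\PP^1)^{m-i}$ the coordinates
$(z,v_i,\dots,v_{m-1})$, and put $v_m=1-h(z)$. Define open subsets
\[
\overline V_i=\{v_j\neq v_{j+1}\text{ for }i\leq j<m\},\qquad
V_i=\overline V_i\cap\{v_i\neq1\}.
\]
For $i<m$, the complement $\overline V_i-V_i$ is the smooth divisor $v_i=1$,
and it equals $V_{i+1}$. Also put
\[
W=\{z\in\A^N\mid z_1=1,\ h(z)\neq0\}.
\]
Since $h$ is homogeneous and divisible by $z_1$, the map
$(z,t)\mapsto tz$ identifies $W\times\G$ with $V_m=\{h\neq0\}$. So $V_m$ is
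the complement of the divisor $W\times\{0\}$ in $W\times\A^1$.

\begin{lemma}\label{split}
The composite of tube maps
\[
\partial_V:M(W)(m)[m]\to M(V_m)(m-1)[m-1]\to\dots\to M(V_1)
\]
is a split monomorphism.
\end{lemma}

\begin{proof}
The first arrow splits because the section $t=1$ gives a section of
$M(W\times\G)\to M(W\times\A^1)$. Let $i<m$. Choosing
$v_{m-1},v_{m-2},\dots,v_i$ in turn shows that $\overline V_i$ is an iterated
$\A^1$-bundle over $\A^N$. Hence $M(\overline V_i)=\Z$. The non-empty open
set $V_i$ has an $F$-point, since $F$ is infinite. So
$M(V_{i+1})(1)[1]\to M(V_i)$ is a split monomorphism.
\end{proof}

By the end of section $2$, we have a morphism
\[
\varphi=(\ell,v_1,\dots,v_{m-1}):U_n'\longrightarrow V_1 .
\]
We now show that the tube can be lifted so as to avoid every divisor that
was removed in the definition of $U_n$.

\begin{proposition}\label{key}
There is a morphism $\partial_U:M(W)(m)[m]\to M(U_n)$ such that
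$\varphi_*\circ\partial_U=\partial_V$.
\end{proposition}

\begin{proof}
\textbf{Step 1: the equation of the removed divisors.}
Put $\delta_i=v_i-1$. We work on $T\times\A^{m-1}$ with coordinates
$\delta_1,\dots,\delta_{m-1}$, and we have $\delta_m=-f$. Represent the marked
points by vectors: $\infty$ by $(1,0)$, a point $a$ equal to $0$, $1$ or a
variable by $(a,1)$, and $w_i$ by the image of $(1+\delta_i,1)$ under the
matrix $\Gamma_i$. Write $|ab|$ for the determinant of the vectors with
labels $a,b$. The part of $U_n$ in this chart is defined by the
non-vanishing of the polynomials
\begin{equation}\label{factors}
|ab|,\qquad |ac|\,|be|-\lambda\,|ae|\,|bc|,
\end{equation}
for distinct labels $a,b,c,e$ and $\lambda\in\Lambda$. They are non-zero
elements of $R[\delta_1,\dots,\delta_{m-1}]$, because $U_n$ is dense. Each of
them involves at most four labels. By (\ref{local}), all its coefficients
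lie in a ring of the kind considered in Proposition \ref{mask}.

Let $\Phi_1$ be the product of all the polynomials (\ref{factors}) and of
$\delta_1\prod_{j=1}^{m-1}(\delta_j-\delta_{j+1})$. For $i=1,\dots,m-1$, define
\[
\Phi_i=\delta_i^{e_i}\,\overline\Phi_i\quad\text{with }
\delta_i\nmid\overline\Phi_i,\qquad
\Phi_{i+1}=\overline\Phi_i|_{\delta_i=0}.
\]
By induction, $\Phi_i$ is divisible by
$\delta_i\prod_{j=i}^{m-1}(\delta_j-\delta_{j+1})$. Therefore $e_i\geq1$, the
polynomial $\overline\Phi_i$ is divisible by
$\prod_{j=i}^{m-1}(\delta_j-\delta_{j+1})$, and $\Phi_m\in R$ is divisible by $f$.

The element $\Phi_m$ is the coefficient of the lexicographically smallest
monomial of $\Phi_1$. It is the product of the corresponding coefficients of
the factors. For the factors (\ref{factors}) we apply Proposition
\ref{mask}, and the remaining factors contribute $\pm f$. Since $L$ is
irreducible, we obtain
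\begin{equation}\label{lowest}
\Phi_m=f^e\psi,\qquad e\geq1,\quad\psi|_L\neq0 .
\end{equation}

\textbf{Step 2: the tubes along the chain.}
In $T\times\A^{m-i}$, with coordinates $\delta_i,\dots,\delta_{m-1}$, put
$O_i=\{\Phi_i\neq0\}$ and, for $i<m$,
$\overline O_i=\{\overline\Phi_i\neq0\}$. Then $O_1\subset U_n$. Moreover
$\overline O_i-O_i$ is the smooth divisor $\delta_i=0$, and it equals $O_{i+1}$.
By the divisibility of $\overline\Phi_i$ noted above,
$(\ell,v_i,\dots,v_{m-1})$ maps $\overline O_i$ to $\overline V_i$. The
scheme-theoretic preimage of $V_{i+1}$ is $O_{i+1}$. So we have commutative
squares
\begin{equation}\label{sq1}
\begin{CD}
M(O_{i+1})(1)[1]@>\partial>>M(O_i)\\
@VVV @VVV\\
M(V_{i+1})(1)[1]@>\partial>>M(V_i).
\end{CD}
\end{equation}

\textbf{Step 3: the last tube.}
By (\ref{lowest}), $O_m=\{f\psi\neq0\}\subset T$. Consider
\[
\overline O_m=\{(x,z,t)\in T\times W\times\A^1\mid
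\ell(x)=tz,\ \psi(x)\neq0\}.
\]
It is smooth over $W\times\A^1$, because $\ell$ is smooth. Its open part
$t\neq0$ is $O_m$, and the induced map to $W\times\G=V_m$ is $\ell$. Its
divisor $t=0$ is $L^{\circ}\times W$, where $L^{\circ}=L\cap\{\psi\neq0\}$. We
get a commutative square
\begin{equation}\label{sq2}
\begin{CD}
M(L^{\circ}\times W)(1)[1]@>\partial>>M(O_m)\\
@VVV @VVV\\
M(W)(1)[1]@>\partial>>M(V_m).
\end{CD}
\end{equation}
By (\ref{lowest}), $L^{\circ}$ is non-empty, so it has an $F$-point. This
point gives a section of the left vertical arrow. Let $\partial_U$ be the
composite of this section, the upper arrows of (\ref{sq2}) and (\ref{sq1}),
suitably twisted and shifted, and $M(O_1)\to M(U_n)$. The squares show that
$\varphi_*\circ\partial_U=\partial_V$.
\end{proof}

\section{The motives of the spaces $U_n$}
\begin{proof}[Proof of Theorem \ref{main}]
By Jouanolou's lemma \cite{Jo}, a quasi-projective variety carries a torsor
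under a vector bundle whose total space is affine. So we may assume that $X$
is affine. After multiplying its components by affine spaces, we may also
assume that it is non-empty and of pure dimension. Embed $X$ in $\A^r$ with
codimension $c\geq1$, and let $g_1,\dots,g_b$ be its equations. By the Gysin
triangle, $M(X)(c)[2c-1]$ is a direct summand of $M(\A^r-X)$.

Put $h_0=\xi_1g_1+\dots+\xi_bg_b$, a polynomial on $\A^{r+b}$. Rescaling the
$\xi_j$ gives
\[
\{h_0\neq0\}\cong\G\times\{h_0=1\},
\]
and $\{h_0=1\}$ is an $\A^{b-1}$-bundle over $\A^r-X$. Hence $M(\A^r-X)$ is a
direct summand of $M(\{h_0\neq0\})$.

Homogenize $h_0$ with a new variable $z_1$, and let $h$ be $z_1$ times the
result. Then $W=\{h_0\neq0\}$. Let $n$ be large and
$U_n\subset\Omega\subset U_n'$. By Proposition \ref{key} and Lemma
\ref{split}, the composite
\[
M(W)(m)[m]\xrightarrow{\ \partial_U\ }M(U_n)\longrightarrow M(\Omega)
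\xrightarrow{\ \varphi_*\ }M(V_1)
\]
is a split monomorphism. Therefore $M(W)(m)[m]$ is a direct summand of
$M(\Omega)$. The theorem follows with $p=c+m$ and $q=2c+m-1$.
\end{proof}

For Theorem \ref{nori}, we recall the facts about Nori motives that we
need \cite[Chapters 9 and 10]{HM}.
\begin{enumerate}
\item[(N1)] They form a Tannakian category with a faithful exact Betti
realization. It contains the groups $H^k(X,Z)$ for closed pairs of varieties
over $F$. Pull-backs, the connecting maps of triples and the K\"unneth
isomorphisms are morphisms of motives.
\item[(N2)] Every object is a subquotient of a Tate twist of a finite direct
sum of motives $H^k(X,Z)$ with $X$ affine.
\item[(N3)] There is a contravariant triangulated tensor functor from
$DM_{gm}(F)$ to the bounded derived category of Nori motives, under which
$M(X)(p)$ has the cohomology objects $H^k(X)(-p)$ (see also \cite{Ha}).
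\end{enumerate}

The following lemma turns relative cohomology into absolute cohomology, one
divisor at a time.

\begin{lemma}\label{conic}
Let $X$ be a variety, $B'\subset X$ a closed subset, and $B$ the zero locus
of a section $s$ of a line bundle $\mathcal L$. Put
\[
X^+=\{(x,a,b)\mid x\in X,\ a\in\A^1,\ b\in\mathcal L_x,\ ab=s(x)\},
\]
with its projection $\pi$ to $X$. Then $H^k(X,B\cup B')(-1)$ is a direct
summand of $H^{k+1}(X^+,\pi^{-1}B')$.
\end{lemma}

\begin{proof}
Write $D=B\cup B'$. Define $\iota:X\times\G\to X^+$ by
$\iota(x,a)=(x,a,s(x)/a)$. We claim that
\begin{equation}\label{iota}
\iota^*:H^{k+1}(X^+,\pi^{-1}D)\longrightarrow H^{k+1}(X,D)\oplus H^k(X,D)(-1)
\end{equation}
is an isomorphism. By (N1) we can check this on complex points.

Choose a hermitian metric on $\mathcal L$, and let $X^0\subset X^+$ be given
by $|a|=|b|$. Rescale $a$ and $b$ by non-negative factors, keeping $ab$ fixed,
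so that $|a|^2-|b|^2$ goes linearly to $0$. This is a deformation retraction
of $X^+$ onto $X^0$ over $X$. For $0\leq\epsilon\leq1$, define
$\iota_\epsilon:X\times S^1\to X^+$ by
\[
a=\theta\bigl(\epsilon+(1-\epsilon)|s(x)|^{1/2}\bigr),\qquad b=s(x)/a,
\]
with $b=0$ when $s(x)=0$. This is a continuous homotopy over $X$, since
$|b|\leq|s|^{1/2}$ wherever $|s|\leq1$. The map $\iota_1$ is the restriction
of $\iota$. The map $\iota_0:X\times S^1\to X^0$ is proper and is a
homeomorphism over $X-B$. So it induces an isomorphism on cohomology relative
to the parts lying over $D$. This proves the claim.

The section $\kappa=\iota(\,\cdot\,,1)$ of $\pi$ gives a split surjection
$\kappa^*$ from the long exact sequence of the triple
$(X^+,\pi^{-1}D,\pi^{-1}B')$ to that of $(X,D,B')$. On the terms
$H^*(\pi^{-1}D,\pi^{-1}B')$ it is an isomorphism, by excision and because
$\pi^{-1}B$ contracts fiberwise onto $B$. So the kernels of $\kappa^*$ on
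$H^{k+1}(X^+,\pi^{-1}D)$ and on $H^{k+1}(X^+,\pi^{-1}B')$ are isomorphic. The
first kernel is $H^k(X,D)(-1)$ by (\ref{iota}), and the second is a direct
summand.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nori}]
(a) By Jouanolou's lemma, we may assume that $X$ is closed in some $\A^r$. In
$\A^{r+1}$, put
\[
C_1=(Z\times\A^1)\cup(\A^r\times\{1\}),\qquad C=(X\times\{0\})\cup C_1 .
\]
The set $C_1$ is contractible. Excision and the sequence of the triple give
\[
H^k(X,Z)\cong H^k(C,C_1)\cong H^{k+1}(\A^{r+1},C).
\]
By resolution of singularities, there is a projective morphism
$X_1\to\A^{r+1}$ which is an isomorphism outside $C$, such that $X_1$ is
smooth and the preimage of $C$ is a simple normal crossing divisor
$B_1\cup\dots\cup B_l$. The motive above is then
$H^{k+1}(X_1,B_1\cup\dots\cup B_l)$.

Apply Lemma \ref{conic} with $B=B_1$ and $B'=B_2\cup\dots\cup B_l$. Locally,
$s$ is one of the coordinates, and the equation $ab=s$ eliminates it. So
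$X_1^+$ is smooth and quasi-projective, and the preimages of $B_2,\dots,B_l$
are smooth divisors with normal crossings. After $l$ such steps,
$H^k(X,Z)(-l)$ is a direct summand of $H^{k+1+l}(X')$ for a smooth
quasi-projective variety $X'$. Now (a) follows from Theorem \ref{main} for
$X'$, together with (N3).

(b) Taking the product of a pair with $(\A^1,\{0,1\})$ raises the degree by
one without changing the motive. Using this and disjoint unions, a finite
direct sum as in (N2) is a single $H^k(X,Z)$. So the first assertion follows
from (a). The group $H^1(U_4)$ is a non-zero sum of copies of $\Q(-1)$. Hence
an element of the motivic Galois group which acts trivially on all $H^*(U_n)$
acts trivially on their twists, and so on every motive.
\end{proof}

\section{Periods and the dilogarithm}
In this section $\Lambda=\{-1\}$. Thus $F=\Q$, and $U_n$ is the space of
configurations without harmonic quadruples.

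\begin{corollary}
(a) Let $\varpi$ be a period in the sense of Kontsevich and Zagier. There are
integers $p\geq0$ and $n$, a closed regular differential form $\omega$ on $U_n$
defined over $\Q$, and a closed cycle $\Delta$ in $U_n(\C)$, such that
\[
(2\pi i)^p\,\varpi=\int_\Delta\omega .
\]
(b) Let $X$ be a quasi-projective variety over $\Q$. Each Galois representation
$H^k(X_{\overline\Q},\Q_\ell)$ is a direct summand of a Tate twist of
$H^{k'}((U_n)_{\overline\Q},\Q_\ell)$ for some $k'$ and all large $n$.
\end{corollary}

\begin{proof}
The number $\varpi$ is the pairing of a de Rham class and a rational homology
class of some $H^k(X,Z)$ with $X$ quasi-projective over $\Q$
\cite[Chapters 11 and 12]{HM}. By Theorem \ref{nori}(a), $(2\pi i)^p\varpi$ is
such a pairing for $H^{k'}(U_n)$. Since $U_n$ is smooth and affine, the de Rham
class is represented by a closed regular form. A denominator of the homology
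class can be moved into this form. This proves (a). For (b), apply the
$\ell$-adic realization to Theorem \ref{nori}(a).
\end{proof}

In particular, the multiple polylogarithm motives of \cite{Wa} with algebraic
arguments occur, after extension of scalars and a twist, in the absolute
cohomology of this one sequence of varieties. The arguments no longer appear in
the equations of the divisors. They affect only the number of marked points and
the choice of the summand.

For the dilogarithm, the passage from relative to absolute cohomology is easy to
write down. Let $z$ be rational with $0<|z|<1$, and start from
\[
Li_2(z)=\int_0^1\!\!\int_0^1\frac{z\,dt_1\,dt_2}{1-zt_1t_2}.
\]
Apply Lemma \ref{conic} to the two sections $t_1(1-t_1)$ and $t_2(1-t_2)$. We
obtain the smooth affine fourfold
\[
X'=\{a_1b_1=t_1(1-t_1),\quad a_2b_2=t_2(1-t_2),\quad zt_1t_2\neq1\}.
\]
The square is replaced by the product $\Sigma$ of the two spheres given by
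$0\leq t_j\leq1$ and $b_j=\overline{a_j}$. The form $dt_j\wedge da_j/a_j$ is
regular on the quadric $a_jb_j=t_j(1-t_j)$. Integrating first over the circles
in the coordinates $a_j$, we get
\[
(2\pi i)^2Li_2(z)=\int_\Sigma\frac{z}{1-zt_1t_2}\;
dt_1\wedge\frac{da_1}{a_1}\wedge dt_2\wedge\frac{da_2}{a_2}.
\]
Theorem \ref{main}, applied to $X'$, carries this integral to $U_n$.

\end{document}
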